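\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Bethe--Sommerfeld property in magnetic fields]{The Bethe--Sommerfeld property for Iwatsuka Hamiltonians and for periodic magnetic fields with non-zero flux}
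\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the spectrum of a magnetic Schr\"odinger operator contains a half-line when the field has a non-zero mean. For the Iwatsuka Hamiltonian we show that it does if the field is bounded, continuous, non-constant and has a limit on one side. This proves a conjecture of Exner and Kova\v r\'\i k. We also determine all smooth periodic fields of one variable for which infinitely many gaps stay open, and find non-constant analytic ones. We then consider fields that are periodic with respect to a lattice and have rational flux. In dimension three we prove the Bethe--Sommerfeld conjecture for all smooth magnetic fields and electric potentials. In dimension two we prove it for an open dense set of fields, which contains every non-constant trigonometric polynomial.
\end{abstract}

\maketitle

\section{Introduction}

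\subsection{Context and motivation}

Consider a real function $b\in L^\infty(\R)$, regarded as a magnetic field in the plane that depends on the first coordinate only, and put $a(x)=\int_0^xb(t)\,\rd t$. The Iwatsuka Hamiltonian \cite{Iw} is the operator
$$H_0=-\partial_x^2+(-i\partial_y-a(x))^2\qquad\text{in }L^2(\R^2).$$

\emph{Band functions.} The Fourier transform in $y$ turns $H_0$ into the direct integral of the operators $h(k)=-\partial_x^2+(a(x)-k)^2$, $k\in\R$, and
\begin{equation}\label{union}
\sigma(H_0)=\overline{\textstyle\bigcup_{k\in\R}\sigma(h(k))}.
\end{equation}
If $|a(x)|\to\infty$ as $|x|\to\infty$, the spectrum of $h(k)$ is a sequence of eigenvalues $E_n(k)$, continuous in $k$. We then set
\begin{equation}\label{defm}
N(E,k)=\#\{n:E_n(k)<E\},\qquad \fm(E)=\sup_kN(E,k)-\inf_kN(E,k).
\end{equation}
At least $\fm(E)$ band functions take the value $E$. In particular, $\fm$ vanishes outside the spectrum.

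For a constant field $B>0$ the bands reduce to the Landau levels $(2n-1)B$, and there are infinitely many gaps. For the increasing fields with limits $0<b_-<b_+$, whose thresholds were analyzed by Miranda and Popoff \cite{MP}, the bands are $[(2n-1)b_-,(2n-1)b_+]$, and they overlap for large $n$. In this example the overlap is forced by the two different limits. Exner and Kova\v r\'\i k \cite{EK} studied non-constant fields that are equal to $B$ outside a bounded interval. They proved under additional hypotheses that the number of gaps is finite, and conjectured that this is always so, possibly subject to some regularity of the field. Fields with equal limits have recently been considered again in \cite{Ma}, in connection with absolute continuity.

The same question for periodic operators is the Bethe--Sommerfeld conjecture. For $-\Delta+V$ it was proved in dimension two in \cite{PoS,DT}, in dimension three in \cite{Sk}, up to dimension four in \cite{HM}, and in all dimensions $d\ge2$ in \cite{Pa}. Periodic \emph{vector potentials} were treated by Mohamed \cite{Mo} and Karpeshina \cite{Ka} for $d=2$, and by Parnovski and Sobolev \cite{PS} for all $d\geq2$. Such potentials produce only fields of zero flux, whereas Floquet theory applies to all periodic fields of rational flux. When the flux is not zero the vector potential grows linearly, and the operator is no longer a periodic perturbation of the Laplacian. Elton \cite{El} proved the conjecture for $d=3$ and a \emph{constant} field of rational flux. To our knowledge it has remained open for non-constant fields of non-zero flux, both in the plane and in space.

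\subsection{Description of the main results}

In Section \ref{S:overlap} we prove the conjecture of Exner and Kova\v r\'\i k for fields that are continuous or non-negative. It is enough that the field have a limit on one side (Theorem \ref{T:iwa}). In their setting we obtain $\fm(E)\ge cE^{1/4}$, and the exponent is optimal. In Section \ref{S:gaps} we show that non-constancy alone does not close the gaps. Theorem \ref{T:per} identifies all smooth periodic fields of one variable with infinitely many gaps, by an arithmetic condition.

Sections \ref{S:periodic}--\ref{S:proofs} concern fields that are periodic in every direction. Our main result is Theorem \ref{T:3d}: \emph{in dimension three, the Bethe--Sommerfeld conjecture holds for every smooth periodic magnetic field of rational flux and every smooth periodic electric potential.} In dimension two the corresponding statement is false, even for non-constant fields. Theorem \ref{T:2d} shows that it is true for an open dense set of fields containing all non-constant trigonometric polynomials.

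All these results come from one mechanism. In a gap, $N(E,k)$ does not depend on $k$. At high energy, its dependence on $k$ is governed by the distribution of the holonomy of the vector potential along straight lines. Gaps at arbitrarily high energies force this distribution and one of its translates to add up to a uniform measure. In dimension three this is impossible for a topological reason.

The study of the Fourier coefficients of $N(E,\cdot)$ goes back to Dahlberg and Trubowitz \cite{DT}, and the use of long-time propagation for this problem to Helffer and Mohamed \cite{HM,Mo}. Integrals of the holonomy are known as spectral invariants of line bundles over tori, see \cite{ER}. In dimension three, propagation estimates for times shorter than a cyclotron period just fail to give the required accuracy. The main additional step is Proposition \ref{P:fine}, which reaches energy intervals of length $o(1)$.

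We say nothing about irrational flux or about $d\ge4$, and in the plane we determine the exceptional fields completely only among those depending on one variable.

\section{Overlap of the band functions}\label{S:overlap}

The main case will be that in which
\begin{equation}\label{coarse}
\ell:=\sup_{k\in\R}\ \diam a^{-1}([k-1,k+1])<\infty .
\end{equation}
This holds for instance if $\liminf_{|x|\to\infty}b(x)>0$, and it implies that $|a(x)|\to\infty$.

\begin{notation}
Let $\mu$ be the image of Lebesgue measure under $a$. For $R>0$ put
$$s_R(k)=\frac1\pi(R^2-k^2)_+^{1/2},\qquad S_R(k)=\mu*s_R(k)=\frac1\pi\int_\R\big(R^2-(a(x)-k)^2\big)_+^{1/2}\rd x .$$
We write $\hat\varphi(t)=\int e^{-itk}\varphi(k)\,\rd k$, so that $\hat s_R(t)=RJ_1(Rt)/t$ with $J_1$ the Bessel function, and $\osc=\sup-\inf$. A trigonometric polynomial on $\R$ is a finite linear combination of functions $e^{i\lambda x}$, $\lambda\in\R$. The frequencies need not be commensurable.
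\end{notation}

\begin{theorem}\label{T:iwa}
Let $b\in L^\infty(\R)$ be non-constant, and either continuous or non-negative. Assume one of the following:
\begin{enumerate}
\item[a)] $b$ has a limit at $+\infty$ or at $-\infty$;
\item[b)] $\operatorname{ess\,inf}|b|=0$;
\item[c)] $b$ is a trigonometric polynomial.
\end{enumerate}
Then $\sigma(H_0)$ contains a half-line. If \eqref{coarse} holds, there is $c>0$ such that $\fm(E)\ge cE^{1/4}$ for all large $E$.
\end{theorem}

\begin{corollary}\label{C:EK}
Let $b\in L^\infty(\R)$ be non-constant, continuous or non-negative, and equal to $B>0$ outside a bounded interval. Then $\sigma(H_0)$ has finitely many gaps. If $\int(b-B)=0$, then $\fm(E)\asymp E^{1/4}$ as $E\to\infty$.
\end{corollary}

\subsection{Reduction and eigenvalue counting}

\begin{lemma}\label{L:reduc}
If \eqref{coarse} fails, then $\sigma(H_0)$ contains a half-line.
\end{lemma}

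\begin{proof}
There are compact intervals $I_n$, with $|I_n|\to\infty$, at whose endpoints the values of $a$ differ by at most $2$. We pass to subsequences freely. If $\osc_{I_n}a$ is bounded, let $x_n$ be the midpoint of $I_n$. Otherwise the maximum or the minimum of $a$ on $I_n$ differs from the endpoint values by an amount tending to infinity, and we let $x_n$ be a point where it is attained. Since $a$ is Lipschitz, $\dist(x_n,\partial I_n)\to\infty$ in both cases. Hence $a(x_n+\cdot)-a(x_n)$ converges locally uniformly to a function $\tilde a$ that is bounded above or bounded below.

Let $\lambda(k)$ be the bottom of the spectrum of $\tilde h(k)=-\partial_x^2+(\tilde a-k)^2$. The function $\lambda$ is unbounded and $\sqrt\lambda$ is $1$-Lipschitz, so the range of $\lambda$ contains a half-line. As $C_0^\infty(\R)$ is a core for $\tilde h(k)$, translating approximate eigenfunctions gives $\dist\big(\lambda(k),\sigma(h(k+a(x_n)))\big)\to0$. By \eqref{union}, $\lambda(k)\in\sigma(H_0)$.
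\end{proof}

Let $Q$ be positive and Lipschitz on a compact interval $I$, and let $u\neq0$ be a real solution of $u''+Qu=0$. The Pr\"ufer angle, defined by $\tan\theta=\sqrt Q\,u/u'$, satisfies
\begin{equation}\label{prufer}
\theta'=\sqrt Q+\frac{Q'}{4Q}\sin2\theta .
\end{equation}
By Sturm's theorem, the number of negative Dirichlet or Neumann eigenvalues of $-\partial_x^2-Q$ on $I$ therefore differs from $\pi^{-1}\int_I\sqrt Q$ by at most $3+\int_I|Q'|/Q$.

\begin{lemma}\label{L:weyl}
Under \eqref{coarse}, $\sup_k|N(R^2,k)-S_R(k)|=O(R^{1/3})$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $p=R-|a-k|$, $q=R^2-(a-k)^2=p(2R-p)$, $\delta=R^{-1/3}$ and $Q=\max(q,R\delta)$. Where $p\ge0$ we have $Rp\le q\le2Rp$ and $|q'|\le2R\|b\|_\infty$. Each set $\{n\le p\le n+1\}$ has measure at most $2\ell$.

Let $\mathcal I_-$ be the family of components of $\{p>\delta\}$ that meet $\{p\ge2\delta\}$, and $\mathcal I_+$ the family of components of $\{p>-\delta\}$ that meet $\{p\ge0\}$. Each of these components contains an interval of length $\delta/\|b\|_\infty$ on which $|p|\le2\delta$. So both families have $O(1/\delta)$ members.

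We have $Q\ge q$ everywhere, $Q=q$ on the intervals of $\mathcal I_-$, and $q<0$ outside those of $\mathcal I_+$. By bracketing, $N(R^2,k)$ lies between the number of negative Dirichlet eigenvalues of $-\partial_x^2-Q$ on $\mathcal I_-$ and the number of its negative Neumann eigenvalues on $\mathcal I_+$. For either family, the integral of $\sqrt Q$ differs from $\pi S_R(k)$ only through the set $\{|p|\le2\delta\}$, hence by $O(\sqrt{R\delta})$. Moreover
$$\int\frac{|Q'|}{Q}\le C\int_{\{p>0\}}\frac{\rd x}{\max(p,\delta)}\le C(\delta^{-1}+\log R).$$
The total error is $O(\sqrt{R\delta}+\delta^{-1}+\log R)=O(R^{1/3})$.
\end{proof}

\subsection{Consequences of a small overlap}

\begin{proposition}\label{P:rigid}
Assume \eqref{coarse}, and let $R_j\to\infty$ satisfy $\fm(R_j^2)=o(R_j^{1/2})$.
\begin{enumerate}
\item[(i)] If $\hat\varphi\in C_0^\infty(0,\infty)$ and $U=\mu*\varphi$, then $U(\cdot+2R_j)-iU\to0$ uniformly.
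\item[(ii)] There is $\bar\rho>0$ such that, for every $\psi\in C_0^\infty(\R)$,
\begin{equation}\label{anti}
\mu*\psi(k)+\mu*\psi(k+4R_j)\longrightarrow2\bar\rho\int\psi\qquad\text{uniformly in }k.
\end{equation}
\item[(iii)] $|b|\ge1/(2\bar\rho)$ almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{L:weyl} gives $\osc S_{R_j}=o(R_j^{1/2})$. By \eqref{coarse}, $\|\mu*\phi\|_\infty\le C\sup_k(1+k^2)|\phi(k)|$ for every Schwartz function $\phi$.

(i) The Hankel expansion of $J_1$ gives, on $\supp\hat\varphi$,
$$(2\pi/R)^{1/2}t^{3/2}\hat s_R(t)=\sum_\pm e^{\pm i(Rt-3\pi/4)}(1+r_{\pm,R}(t)),\qquad\|r_{\pm,R}\|_{C^2}=O(1/R).$$
Convolve $S_{R_j}$ with the function whose Fourier transform is $(2\pi/R_j)^{1/2}t^{3/2}\hat\varphi(t)$. This function has integral zero, so we obtain
$$e^{-3\pi i/4}U(k+R_j)+e^{3\pi i/4}U(k-R_j)\to0$$
uniformly in $k$. This is (i).

(ii) The functions $\kappa_j=2R_j^{-2}s_{R_j}$ are probability densities, and $\osc(\mu*\kappa_j)\to0$. The number $\mu*\kappa_j*\kappa_l(0)$ lies between the infimum and the supremum of both $\mu*\kappa_j$ and $\mu*\kappa_l$. Hence $\mu*\kappa_j$ converges uniformly to a constant $\bar\rho$.

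The function $u=\mu*\psi-\bar\rho\int\psi$ is bounded and uniformly continuous. Consider the functions $\varphi\in L^1(\R)$ such that $u*\varphi+u*\varphi(\cdot+4R_j)\to0$ uniformly. They form a closed subspace. By (i), applied twice, and by complex conjugation, it contains all $\varphi$ with $\hat\varphi\in C_0^\infty(\R\setminus\{0\})$. By density it contains all $\varphi$ of integral zero. If $(\varphi_l)$ is an approximate identity, then $\varphi_l-\kappa_l$ has integral zero and $u*(\varphi_l-\kappa_l)\to u$ uniformly. This proves \eqref{anti}. Taking $\psi\ge0$ we get $\mu\le2\bar\rho\,\rd k$, and so $\bar\rho>0$.

(iii) For every interval $I$ we have $|I|\le\mu(a(I))\le2\bar\rho\,|a(I)|$. Let $I$ shrink to a point where $a$ is differentiable.
\end{proof}

The following lemma will be used again in Section \ref{S:proofs}.

\begin{lemma}\label{L:trig}
Let $a_1,\dots,a_p$ be real functions whose derivatives are non-constant trigonometric polynomials with positive infima. Then $\sum_l(a_l^{-1})'$ is not constant.
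\end{lemma}

\begin{proof}
The $a_l$ are entire and have countably many critical values. Choose $k_0\in\R$ that is not the real part of any of them. Let $a$ be one of the $a_l$. We claim that $a^{-1}$ can be continued analytically along the half-line $k_0+i\tau$, $\tau\ge0$.

Suppose that the continuation $z(\tau)$ exists only for $\tau<\tau_*<\infty$. Since $k_0+i\tau_*$ is not a critical value, $|z(\tau)|\to\infty$ as $\tau\uparrow\tau_*$. Take $\tau_n\uparrow\tau_*$ and put $F_n(\zeta)=a(z(\tau_n)+\zeta)-a(z(\tau_n))$. On every circle $|\zeta|=r$ there is a point where $|F_n|\le\tau_*-\tau_n$. The $F_n$ lie in the finite-dimensional space spanned by $1$, $\zeta$ and the exponentials occurring in $a'$. Their norms in this space are bounded below, because the coefficient of $\zeta$ is the mean value of $a'$. After normalization, a subsequence converges to a non-zero entire function with a zero on every circle $|\zeta|=r$. This is impossible, and the claim follows.

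The function $\operatorname{Im}a$ is bounded on horizontal strips, so $|\operatorname{Im}z(\tau)|\to\infty$ as $\tau\to\infty$. Being real and non-constant, $a'$ has a largest frequency that is positive and a smallest one that is negative. Hence $|a'(z(\tau))|\to\infty$, and $(a^{-1})'(k_0+i\tau)\to0$. The sum in the lemma is positive on $\R$ and its continuation tends to zero, so it is not constant.
\end{proof}

\subsection{Proof of Theorem \ref{T:iwa} and of Corollary \ref{C:EK}}

By Lemma \ref{L:reduc} we may assume \eqref{coarse}, and it suffices to prove the lower bound on $\fm$. If it fails, Proposition \ref{P:rigid} applies to some sequence $R_j$. Part (iii) contradicts b). It also shows that $b$ has a fixed sign, which we may take positive by changing $k$ into $-k$. Thus $a$ is bi-Lipschitz, and $\mu$ has the density $\rho=(a^{-1})'=1/(b\circ a^{-1})$.

In case a), suppose that $b\to b_+$ at $+\infty$. Then $\rho\to1/b_+$ at $+\infty$, and \eqref{anti} gives $\rho=2\bar\rho-1/b_+$. So $b$ is constant, a contradiction. For a limit at $-\infty$, replace $k$ by $k-4R_j$ in \eqref{anti}.

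In case c), put $x_j=a^{-1}(4R_j)$. A subsequence of $b(x_j+\cdot)$ converges uniformly to a non-constant trigonometric polynomial $\tilde b$ with positive infimum. Then $\rho(\cdot+4R_j)\to(\tilde a^{-1})'$ locally uniformly, where $\tilde a(x)=\int_0^x\tilde b$. Now \eqref{anti} gives $(a^{-1})'+(\tilde a^{-1})'=2\bar\rho$, contrary to Lemma \ref{L:trig}. The theorem is proved.

In the corollary, all but finitely many of the intervals $E_n(\R)$ meet the half-line just found, so there are finitely many gaps. If $\int(b-B)=0$, the signed measure $\mu-B^{-1}\rd k$ has compact support and total mass zero. Since $|s_R(k)-s_R(k')|\le(R|k-k'|)^{1/2}$, we get $\osc S_R=O(R^{1/2})$. Lemma \ref{L:weyl} then gives $\fm(E)=O(E^{1/4})$. \qed

\section{Fields with infinitely many gaps}\label{S:gaps}

If $b$ is smooth, periodic and has no zero, then $\rho=|(a^{-1})'|$ is smooth and periodic. We call $t$ a frequency of $\rho$ if $e^{itk}$ occurs in its Fourier series with a non-zero coefficient.

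\begin{theorem}\label{T:per}
Let $b\in C^\infty(\R)$ be periodic, with mean value $B$. Then $\sigma(H_0)$ contains no half-line if and only if $b$ has no zero and there is $r\in\R$ such that
\begin{equation}\label{arith}
e^{irt}=i\qquad\text{for every positive frequency $t$ of $\rho$.}
\end{equation}
In that case there is a sequence of gaps, tending to infinity, of length at least $2|B|-o(1)$.
\end{theorem}

\begin{remark}\label{R:kepler}
Condition \eqref{arith} holds if $\rho$ contains only the harmonics $1,5,9,\dots$ of some frequency, or only the harmonics $3,7,11,\dots$ The simplest example is given by Kepler's equation
$$Bx=a(x)+\frac\varepsilon t\sin(ta(x)),\qquad0<\varepsilon<1,\quad t>0.$$
The field $b=a'$ is analytic and non-constant, with mean $B$ and period $2\pi/(t|B|)$. The collapse of weakly modulated Landau bands near the zeros of a Bessel function is familiar in physics from first-order perturbation theory \cite{PV}. Theorem \ref{T:per} says for which fields it really keeps gaps open at arbitrarily high energy. By Theorem \ref{T:iwa}\,c), the field $B+\varepsilon\cos x$ is not one of them.
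\end{remark}

We need the Bohr--Sommerfeld rule, uniformly in $k$.

\begin{lemma}\label{L:BS}
Let $b$ be smooth, periodic and positive. If $R^2\in\sigma(h(k))$, then $\dist(S_R(k),\Z+\frac12)=o(1)$ as $R\to\infty$, uniformly in $k$.
\end{lemma}

\begin{proof}
Let $u$ be a real eigenfunction, $x_-<x_+$ the zeros of $q=R^2-(a-k)^2$, and $\theta$ the Pr\"ufer angle on $(x_-,x_+)$ for $Q=q$. Put $\lambda_\pm=(2Rb(x_\pm))^{1/3}$. Then $\lambda_-^{-2}q(x_-+s/\lambda_-)\to s$ locally uniformly in $s$ and uniformly in $k$. The function $|u|$ increases on $(-\infty,x_-)$. Hence every normalized limit of $u(x_-+s/\lambda_-)$ solves $U''+sU=0$ and is bounded for $s<0$, so it is a multiple of $\mathrm{Ai}(-s)$. The same argument applies at $x_+$. Fix a large $M$ and put $y_\pm=x_\pm\mp M/\lambda_\pm$. The asymptotics of the Airy function give, modulo $\pi$ and up to $O(M^{-3/2})+o(1)$,
$$\theta(y_-)=\int_{x_-}^{y_-}\sqrt q+\frac\pi4,\qquad\theta(y_+)=-\int_{y_+}^{x_+}\sqrt q-\frac\pi4 .$$
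With $G=q'/(4q^{3/2})$, equation \eqref{prufer} gives $\theta'-\sqrt q=G\theta'\sin2\theta-\sqrt q\,G^2\sin^22\theta$. Integrating by parts,
$$\Big|\theta(y_+)-\theta(y_-)-\int_{y_-}^{y_+}\sqrt q\,\Big|\le\sup_{[y_-,y_+]}|G|+\int_{y_-}^{y_+}\big(|G'|+\sqrt q\,G^2\big).$$
On $(x_-,x_+)$ we have $q\asymp R\dist(x,\{x_-,x_+\})$ and $|q'|+|q''|\le CR$. So the right-hand side is $O(M^{-3/2})+o(1)$. Let $R\to\infty$, and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:per}]
Suppose that $R_j^2\notin\sigma(H_0)$ and $R_j\to\infty$. By Lemma \ref{L:reduc}, Proposition \ref{P:rigid} applies, and $b$ has no zero. Let $T$ be a period of $\rho$. Choosing $\hat\varphi$ in part (i) so as to isolate one positive frequency $t$, we get $e^{2iR_jt}\to i$. Any limit point $r$ of $2R_j$ modulo $T$ satisfies \eqref{arith}.

Conversely, assume \eqref{arith} and, as we may, $b>0$. For $R_j=(r+jT)/2$ we have $\cos(R_jt-3\pi/4)=0$ at every positive frequency $t$. Recall that $J_1(s)=(2/\pi s)^{1/2}\cos(s-3\pi/4)+O(s^{-3/2})$. If $|R^2-R_j^2|\le4B$, it follows that $\hat s_R(t)=O(R^{-1/2})$, uniformly over the non-zero frequencies. The mean of $\rho$ is $1/B$, and therefore
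$$S_R(k)=\frac{R^2}{2B}+O(R^{-1/2})$$
uniformly in $k$. By Lemma \ref{L:BS}, the part of $\sigma(H_0)$ in $(R_j^2-4B,R_j^2+4B)$ lies within $o(1)$ of the odd multiples of $B$.
\end{proof}

\section{Periodic magnetic fields with rational flux}\label{S:periodic}

From now on $d\in\{2,3\}$, the letters $x,y$ denote points of $\R^d$, and $\Gamma\subset\R^d$ is a lattice. The magnetic field is a real, smooth, closed, $\Gamma$-periodic two-form $b=(b_{jl})$, with mean value $\bar b$. For $d=2$ we identify it with the function $b_{12}$. We write $b_{jl}=\partial_jA_l-\partial_lA_j$, where $A$ is the sum of a linear and a smooth periodic vector field. Given a real, smooth, $\Gamma$-periodic potential $V$, we set
$$H=\Pi^2+V,\qquad\Pi_j=-i\partial_j-A_j,\qquad[\Pi_j,\Pi_l]=ib_{jl}.$$
The flux is \emph{rational} if $\bar b(\gamma,\gamma')\in2\pi\Q$ for all $\gamma,\gamma'\in\Gamma$. Replacing $\Gamma$ by an integer multiple, we then assume that $\bar b(\gamma,\gamma')\in2\pi\Z$.

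We recall the Floquet decomposition. The phases of the magnetic translations $T_\gamma u(x)=e^{i\phi_\gamma(x)}u(x-\gamma)$, which commute with the $\Pi_j$, can be chosen so that $\gamma\mapsto T_\gamma$ is a representation of $\Gamma$. Let $\cC$ be a cell of $\Gamma$, let $\Gamma^*=\{q:q\cdot\Gamma\subset2\pi\Z\}$, and give $\T^*=\R^d/\Gamma^*$ the Haar measure $\rd k$ of mass one. Then $H$ is the direct integral over $\T^*$ of the operators
$$H(k)=(\Pi+k)^2+V,$$
acting on the functions invariant under all $T_\gamma$, with the norm of $L^2(\cC)$. These operators have compact resolvent. We denote their eigenvalues by $E_n(k)$ and keep the notation \eqref{defm}.

\begin{theorem}\label{T:3d}
Let $d=3$. For every smooth periodic magnetic field with rational flux and every smooth periodic potential $V$, the spectrum of $H$ has finitely many gaps. Moreover, there is $c>0$ such that $\fm(E)\ge cE^{1/2}$ for all large $E$.
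\end{theorem}

\begin{theorem}\label{T:2d}
Let $d=2$. Fix a lattice and a rational flux, and let $\mathcal B$ be the set of smooth periodic fields with this flux. There is a set $\mathcal G\subset\mathcal B$, open for the uniform norm and dense in the $C^\infty$ topology, with the following properties.
\begin{enumerate}
\item If $b\in\mathcal G$, then for every smooth periodic $V$ the spectrum of $H$ has finitely many gaps, and there is $c>0$ such that $\fm(E)\ge cE^{1/4}$ for all large $E$.
\item $\mathcal G$ contains every non-constant trigonometric polynomial in $\mathcal B$, and every field in $\mathcal B$ whose mean along some closed geodesic of $\R^2/\Gamma$ is zero.
\end{enumerate}
If the flux is not zero, $\mathcal B$ also contains non-constant analytic fields for which the spectrum of $\Pi^2$ has infinitely many gaps.
\end{theorem}

\begin{remark}
When the flux is zero, the intermediate value theorem provides a closed geodesic as in (2), so $\mathcal G=\mathcal B$. For smooth coefficients, the two theorems thus include the finiteness of the number of gaps in \cite{Mo,Ka,El}, and in the magnetic case of \cite{PS} for $d\le3$.
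\end{remark}

Both theorems follow from an asymptotic formula. Put $\Phi(x,y)=\exp\big(i\int_{[y,x]}A\big)$, the integral being taken along the segment from $y$ to $x$. Then
\begin{equation}\label{transport}
(e^{-iz\cdot\Pi}u)(x)=\Phi(x,x-z)\,u(x-z),\qquad z\in\R^d .
\end{equation}
So $T_\gamma e^{i\gamma\cdot\Pi}$ is the multiplication by a function of modulus one, the \emph{holonomy}
$$e^{ig_\gamma(x)}:=e^{i\phi_\gamma(x)}\Phi(x-\gamma,x),\qquad g_\gamma\in C^\infty(\R^d,\R).$$
Since the magnetic translations commute with each other and with $\Pi$, the holonomy is $\Gamma$-periodic, and $e^{ig_{n\gamma}}=e^{ing_\gamma}$ for $n\in\Z$. Conjugating $\Pi_j$ by $T_\gamma e^{i\gamma\cdot\Pi}$ gives
\begin{equation}\label{gradg}
\partial_jg_\gamma(x)=-\sum_l\gamma_l\int_0^1b_{jl}(x+s\gamma)\,\rd s .
\end{equation}
We set
$$c_\gamma=\int_\cC e^{ig_\gamma(x)}\rd x,\qquad e_R(z)=(2\pi)^{-d}\int_{|\xi|<R}e^{i\xi\cdot z}\rd\xi .$$

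\begin{theorem}\label{T:fourier}
Let $\gamma\in\Gamma\setminus\{0\}$ and $\epsilon>0$. As $R\to\infty$,
$$\int_{\T^*}e^{-ik\cdot\gamma}N(R^2,k)\,\rd k=c_\gamma\,e_R(\gamma)+\begin{cases}O(R^\epsilon),&d=2,\\O(R^{95/96}),&d=3.\end{cases}$$
\end{theorem}

The main term oscillates with an amplitude of order $R^{(d-1)/2}$. The next two sections contain the proofs.

\section{A preliminary kernel expansion and its consequences}\label{S:kernel}

\subsection{Growth of magnetic Sobolev norms}

Choose $c_0$ with $H+c_0\ge1$ and put $\|u\|_{(m)}=\|(H+c_0)^{m/2}u\|$. All derivatives of $b$ and $V$ are bounded. By the standard elliptic estimates, this norm is equivalent to the sum of the norms $\|\Pi_{j_1}\cdots\Pi_{j_l}u\|$, $l\le m$. For $\chi\in C_0^\infty(\R^d)$, $R\ge1$ and $|\eta|\le4$, put
$$K=2\eta\cdot\Pi+R^{-1}H,\qquad\alpha(s,\eta,\cdot)=e^{-isK}\chi,\qquad\alpha_0(s,\eta,\cdot)=e^{-2is\eta\cdot\Pi}\chi .$$
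Since $RK+R^2|\eta|^2=e^{-iR\eta\cdot x}He^{iR\eta\cdot x}$, the group $e^{-isK}$ preserves the domains of all powers of $H$, and
\begin{equation}\label{planewave}
e^{-isH/R}(e^{iR\eta\cdot x}\chi)=e^{iR(\eta\cdot x-s|\eta|^2)}\,\alpha(s,\eta,x).
\end{equation}

\begin{lemma}\label{L:growth}
Uniformly for $R\ge1$, $|\eta|\le4$, $s\in\R$ and $x$ in a compact set,
\begin{equation}\label{growth}
|\partial_\eta^\beta\alpha(s,\eta,x)|\le C_\beta(1+|s|)^{2+2|\beta|}.
\end{equation}
For bounded $s$, all derivatives in $(s,\eta)$ of $R(\alpha-\alpha_0)$ are bounded, with the same uniformity.
\end{lemma}

\begin{proof}
The commutator $[K,(H+c_0)^m]=2[\eta\cdot\Pi,(H+c_0)^m]$ is a polynomial of degree at most $2m-1$ in $\Pi$, with smooth periodic coefficients independent of $R$. Hence $u(s)=e^{-isK}u$ satisfies
$$\Big|\frac{\rd}{\rd s}\|u(s)\|_{(m)}^2\Big|\le C\|u(s)\|_{(m)}\|u(s)\|_{(m-1)} .$$
For $T\ge1$ let $\|u\|_{m,T}=\sum_{l\le m}T^{m-l}\|u\|_{(l)}$. By induction on $m$, $\|e^{-isK}u\|_{m,T}\le C_m\|u\|_{m,T}$ for $|s|\le T$. Also $\|\Pi_ju\|_{m,T}\le C_m\|u\|_{m+1,T}$.

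By Duhamel's formula, each derivative in $\eta$ produces one time integration and one factor $\Pi_j$. With $T=1+|s|$ we get
$$\|\partial_\eta^\beta\alpha\|_{(m)}\le CT^{|\beta|}\|\chi\|_{m+|\beta|,T}\le CT^{m+2|\beta|}.$$
The case $m=2$ and the Sobolev embedding give \eqref{growth}. The last assertion follows in the same way from
$$R(\alpha-\alpha_0)(s)=-i\int_0^se^{-i(s-s')K}H\alpha_0(s')\,\rd s' .\qedhere$$
\end{proof}

\subsection{Functions of $H$ varying on the scale $R^\epsilon$}

If $f\in C_0^\infty(\R)$, then $f(H)$ has a smooth kernel, by elliptic regularity.

\begin{proposition}\label{P:kernel}
Let $0<\epsilon<1$. Let $f=f_R$ be smooth, supported in $[R^2/4,4R^2]$, and such that $|f^{(m)}|\le C_mR^{-\epsilon m}$ for all $m\ge0$. Put $z=x-y$ and $\omega=\xi/|\xi|$. Uniformly for $x,y$ in a compact set,
\begin{multline}\label{kernel}
f(H)(x,y)=(2\pi)^{-d}\int_{\R^d} e^{i\xi\cdot z}f(|\xi|^2)\Big(\Phi\big(x,x-(\omega\cdot z)\omega\big)+\frac1R\,r\Big(\frac\xi R\Big)\Big)\rd\xi\\+O(R^{-\infty}).
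\end{multline}
Here $r=r_{x,y,R}$ and all its derivatives are uniformly bounded on $\{1/2\le|\eta|\le2\}$. The remainder depends on $f$ only through the constants $C_m$.
\end{proposition}

\begin{proof}
Take $\chi=1$ on all the balls of center $x$ and radius $|z|$ under consideration. By Fourier inversion,
$$f(H)(x,y)=(2\pi)^{-d}\int e^{-i\xi\cdot y}\big[f(H)(e^{i\xi\cdot}\chi)\big](x)\,\rd\xi .$$
We have $\|(H-|\xi|^2)^m(e^{i\xi\cdot}\chi)\|\le C_m(1+|\xi|)^m$. If $|\xi|\notin[R/3,3R]$, then $|E-|\xi|^2|\ge c(R+|\xi|)^2$ on $\supp f$, so $\|f(H)(e^{i\xi\cdot}\chi)\|_{(2)}\le C_mR^2(R+|\xi|)^{-m}$ for all $m$. We may therefore insert a factor $\psi(|\xi|/R)$, where $\psi\in C_0^\infty(1/4,4)$ equals $1$ on $[1/3,3]$. Put $\check f(t)=\int e^{itE}f(E)\,\rd E$. By \eqref{planewave}, up to $O(R^{-\infty})$,
\begin{equation}\label{osc}
f(H)(x,y)=\frac{R^{d-1}}{(2\pi)^{d+1}}\iint\check f(s/R)\,e^{iR(\eta\cdot z-s|\eta|^2)}\psi(|\eta|)\,\alpha(s,\eta,x)\,\rd\eta\,\rd s .
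\end{equation}

Since $|\check f(t)|\le C_mR^2(1+R^\epsilon|t|)^{-m}$, the region $|s|\ge R^{1-\epsilon/2}$ contributes $O(R^{-\infty})$. Fix $s_0\ge1+4\sup|z|$. For $|s|\ge s_0$ we have $|z-2s\eta|\ge|s|/4$ on the support of $\psi(|\eta|)$. Integrate by parts $m$ times in $\eta$ and use \eqref{growth}. For $s_0\le|s|\le R^{1-\epsilon/2}$, the integral in $\eta$ is bounded by
$$C_m(R|s|)^{-m}|s|^{2+2m}\le C_mR^{2-m\epsilon/2}.$$
Thus we may insert in \eqref{osc} a fixed smooth cutoff in $s$, equal to $1$ on $[-s_0,s_0]$.

Now write out $\check f$, and put $E=R^2\lambda^2$ and $\eta=\varrho\omega$ with $|\omega|=1$. The phase becomes $R\big(\varrho\,\omega\cdot z+s(\lambda^2-\varrho^2)\big)$. In the variables $(s,\varrho)$ it has the single critical point $\varrho=\lambda$, $s=\omega\cdot z/(2\lambda)$, where both cutoffs equal $1$. The Hessian there has determinant $-4R^2\lambda^2$ and signature zero. By \eqref{transport}, the value of $\alpha_0$ at this point is $\Phi(x,x-(\omega\cdot z)\omega)$. Stationary phase with parameters \cite[Section 7.7]{Ho} and Lemma \ref{L:growth} turn \eqref{osc} into
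$$\int f(E)\frac{E^{(d-2)/2}}{2(2\pi)^d}\int_{S^{d-1}}e^{i\sqrt E\,\omega\cdot z}\Big(\Phi\big(x,x-(\omega\cdot z)\omega\big)+\frac{r(\lambda\omega)}R\Big)\rd\omega\,\rd E,$$
with $r$ as stated. This is \eqref{kernel} in polar coordinates.
\end{proof}

\subsection{Smoothed counting functions}

\begin{notation}\label{N:traces}
For a family $X(k)$ of trace class operators on the fibers, put
$$\cT_\gamma(X)=\int_{\T^*}e^{-ik\cdot\gamma}\Tr X(k)\,\rd k,\qquad\|X\|_2^2=\cT_0(X^*X).$$
Inside these expressions, $H$ and $\Pi$ stand for $H(k)$ and $\Pi+k$. Fix $0\le w\in C_0^\infty(-2,2)$ with $w=1$ on $[-1,1]$. Fix a smooth non-increasing $\vartheta$, equal to $1$ on $(-\infty,-1]$, such that $\vartheta-\frac12$ is odd. For $D>0$ put
$$w_D(E)=w\Big(\frac{E-R^2}D\Big),\quad\vartheta_D(E)=\vartheta\Big(\frac{E-R^2}D\Big),\quad P_D=\mathbf 1_{[R^2-D,R^2+D]}(H(k)).$$
\end{notation}

Let $u_{n,k}$ be normalized eigenfunctions of $H(k)$, and $\psi_{n,k}=e^{ik\cdot x}u_{n,k}$. Then $T_\gamma\psi_{n,k}=e^{-ik\cdot\gamma}\psi_{n,k}$ and $f(H)(x,y)=\int_{\T^*}\sum_nf(E_n(k))\psi_{n,k}(x)\overline{\psi_{n,k}(y)}\,\rd k$. Consequently,
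\begin{align}
\cT_\gamma(f(H))&=\int_\cC e^{i\phi_\gamma(x)}f(H)(x-\gamma,x)\,\rd x,\label{floq1}\\
\cT_0(e^{iz\cdot\Pi}f(H))&=\int_\cC\Phi(x,x+z)f(H)(x+z,x)\,\rd x.\label{floq2}
\end{align}

\begin{lemma}\label{L:smooth}
Let $0<\epsilon<1$. For $R^\epsilon\le D\le R$,
\begin{equation}\label{window}
\|P_D\|_2^2\le\cT_0(w_D(H))\le CDR^{d-2}.
\end{equation}
For $D=R^\epsilon$ and $\gamma\in\Gamma\setminus\{0\}$,
\begin{equation}\label{smoothN}
\cT_\gamma(\vartheta_D(H))=c_\gamma e_R(\gamma)+O(D).
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{window} follows from \eqref{floq1} and \eqref{kernel} with $z=0$.

Let now $z=-\gamma$, and let $f$ be as in Proposition \ref{P:kernel}. Subtract the constant $\Phi(x,y)$ from the amplitude in \eqref{kernel}. The leading part of the difference vanishes at the critical points $\omega=\pm z/|z|$ of $\omega\mapsto\omega\cdot z$. By stationary phase on the sphere, the angular integral of the difference at $|\xi|=\varrho\in[R/2,2R]$ is $\sum_\pm e^{\pm i\varrho|z|}q_\pm(\varrho)$, where $|q_\pm|+R|q_\pm'|\le CR^{-(d+1)/2}$. One integration by parts in $\varrho$ gives
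$$f(H)(x,y)=\Phi(x,y)\,f(-\Delta)(x,y)+O\big(R^{(d-3)/2}\|f'\|_{L^1}\big)+O(R^{-\infty}).$$
Decompose $\vartheta_D$ by a dyadic partition of unity. The piece of lowest energy does not depend on $R$ and contributes $O(1)$. The other $O(\log R)$ pieces have bounded total variation, and they satisfy the hypotheses of Proposition \ref{P:kernel} uniformly, with $R$ replaced by numbers $2^l\le4R$. As $d\le3$, \eqref{floq1} yields
$$\cT_\gamma(\vartheta_D(H))=c_\gamma\,\vartheta_D(-\Delta)(0,\gamma)+O(\log R).$$
Finally, $\frac{\rd}{\rd E}e_{\sqrt E}(\gamma)$ is bounded for $d\le3$, so $\vartheta_D(-\Delta)(0,\gamma)=e_R(\gamma)+O(D)$.
\end{proof}

The next lemma says that few states have their momentum close to a given plane.

\begin{lemma}\label{L:plane}
Let $d=3$, $R^\epsilon\le D\le R$ and $R^{1/2}\le L\le R$. Uniformly in the unit vector $\omega$,
$$\|(\omega\cdot\Pi\pm iL)^{-1}P_D\|_2\le C(D/L)^{1/2}.$$
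\end{lemma}

\begin{proof}
Choose $\zeta\in L^1(\R)$ with $\zeta(t)\ge(1+t^2)^{-1}$ and $\hat\zeta$ compactly supported. A multiple of the convolution of $(1+t^2)^{-1}$ with the Fej\'er kernel will do. Then
$$L^2\|(\omega\cdot\Pi\pm iL)^{-1}P_D\|_2^2\le\frac1{2\pi}\int\hat\zeta(s)\,\cT_0\big(e^{is\omega\cdot\Pi/L}w_D(H)\big)\rd s .$$
Apply \eqref{floq2} and \eqref{kernel} with $z=s\omega/L$. The phase in \eqref{floq2} and the amplitude in \eqref{kernel} are $1+O(1/L)$. So the right-hand side equals
$$\frac{|\cC|}{(2\pi)^3}\int\zeta(\omega\cdot\xi/L)\,w_D(|\xi|^2)\,\rd\xi+O(RD/L).$$
Every plane meets the support of $w_D(|\xi|^2)$ in a set of area at most $4\pi D$. The integral is therefore $O(LD)$, and $RD/L\le LD$.
\end{proof}

\section{Proof of the Bethe--Sommerfeld property}\label{S:proofs}

\subsection{Short energy intervals in dimension three}

In this subsection $d=3$, all operators act on the fibers, and we write $H$, $\Pi$ for $H(k)$, $\Pi+k$. Bounds on operator norms are uniform in $k$.

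The error $O(R^{1+\epsilon})$ that \eqref{window} allows is larger than the main term of Theorem \ref{T:fourier}. To improve it we use the momentum along the mean field. The force acting on this component has mean zero, so the component is almost conserved for most states. A small displacement of $k$ along the mean field then acts on these states as a shift of the energy.

We first show that a function of mean zero has few matrix elements inside an energy window. This is a quantitative estimate of quantum ergodicity type; compare \cite{MR}.

\begin{lemma}\label{L:QE}
Let $F$ be a smooth periodic function of mean zero, and let $R^\epsilon\le D\le R^{3/4}$. Then $\|P_DFP_D\|_2\le C_F(R^{3/4}D)^{1/2}$.
\end{lemma}

\begin{proof}
Let $q\in\Gamma^*\setminus\{0\}$. Put $u=q\cdot\Pi/|q|$, $L=R^{3/4}$, $Y=(u+iL)^{-1}$, $H'=H-R^2$ and $P=P_D$. The operator $Y=-i\int_0^\infty e^{isu-sL}\rd s$ preserves smooth functions, by \eqref{transport}. This justifies the commutations below. From $[H,e^{iq\cdot x}]=e^{iq\cdot x}(2|q|u+|q|^2)$ and $H'Y=YH'-Y[H,u]Y$ we obtain
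\begin{equation}\label{cohom}
e^{iq\cdot x}=\frac1{2|q|}\Big(H'e^{iq\cdot x}Y-e^{iq\cdot x}YH'+e^{iq\cdot x}Y[H,u]Y\Big)+\Big(iL-\frac{|q|}2\Big)e^{iq\cdot x}Y .
\end{equation}
The operator $[H,u]$ has degree one in $\Pi$, with coefficients bounded uniformly in $q$. Also $\Pi_jY=Y\Pi_j-Y[\Pi_j,u]Y$ and $\|\Pi_jP\|\le CR$. Hence $\|Y[H,u]YP\|\le CR/L^2$, and by \eqref{window},
$$\|Y[H,u]YP\|_2\le CRL^{-2}(RD)^{1/2}=CD^{1/2}.$$
After multiplication by $P$ on both sides, the other terms of \eqref{cohom} are bounded by $C(D+L+|q|)\|YP\|_2$. Lemma \ref{L:plane} now gives $\|Pe^{iq\cdot x}P\|_2\le C|q|(LD)^{1/2}$. Summing the Fourier series of $F$ finishes the proof.
\end{proof}

\begin{proposition}\label{P:fine}
Let $\gamma\in\Gamma$, possibly zero, and $R^\epsilon\le D\le\frac12R^{1/12}$. Let $f$ be smooth and supported in $W=[R^2-D,R^2+D]$, with $|f|,|f'|,|f''|\le M$. Then
$$|\cT_\gamma(f'(H))|\le CMD^2R^{23/24},$$
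where $C$ does not depend on $f$, $D$ or $R$.
\end{proposition}

\begin{proof}
An antisymmetric $3\times3$ matrix is singular, so there is a unit vector $e$ with $\bar b(\cdot,e)=0$. Put
$$v=e\cdot\Pi,\qquad\partial=e\cdot\nabla_k,\qquad L=R^{11/12},\qquad Y=(v+iL)^{-1},\qquad P=P_D .$$
Then $\partial H=2v$ and $\partial Y=-Y^2$. Along a line $k+te$, the eigenvalues and eigenfunctions of $H$ can be chosen analytic in $t$. So $f(H)$ is a smooth family of finite rank operators along such a line. Define the finite rank operator $Z=\partial(f(H))-2f'(H)v$. Since $1=vY+iLY$,
\begin{equation}\label{three}
f'(H)=iLf'(H)Y+\tfrac12\partial(f(H))Y-\tfrac12ZY .
\end{equation}

\emph{The first term.} By the Cauchy--Schwarz inequality, \eqref{window} and Lemma \ref{L:plane},
$$L|\cT_\gamma(f'(H)Y)|\le ML\|P\|_2\|YP\|_2\le CMD(RL)^{1/2}=CMDR^{23/24}.$$

\emph{The second term.} The function $k\mapsto\Tr(f(H)Y)$ is $\Gamma^*$-periodic. Integration by parts on $\T^*$ gives
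$$\cT_\gamma\big(\partial(f(H))Y\big)=\cT_\gamma\big(f(H)(Y^2+i(e\cdot\gamma)Y)\big)=O(MRD/L).$$

\emph{The third term.} In an orthonormal basis of eigenfunctions of $H$, first-order perturbation theory gives
$$Z_{nm}=2\Big(\frac{f(E_n)-f(E_m)}{E_n-E_m}-f'(E_n)\Big)v_{nm},$$
with $Z_{nm}=0$ if $E_n=E_m$. Thus $Z_{nm}$ vanishes unless $E_n\in W$ or $E_m\in W$. Let $F=i[H,v]$, so that $|F_{nm}|=|E_n-E_m|\,|v_{nm}|$. Then
$$|Z_{nm}|\le4M\,\frac{|F_{nm}|}{\max(1,|E_n-E_m|)},$$
and the right-hand side is symmetric in $n$ and $m$. Put $D'=R^{1/12}$ and $P'=P_{D'}$. If $E_m\in W$ and $|E_n-R^2|>D'$, then $|E_n-E_m|\ge D'/2$. Applying the Cauchy--Schwarz inequality to $\int\sum_{n,m}|Z_{nm}||Y_{mn}|\,\rd k$, we find
\begin{equation}\label{ZY}
|\cT_\gamma(ZY)|\le CM\Big(\|P'FP\|_2+\frac{\|FP\|_2}{D'}\Big)\big(\|YP\|_2+\|Y^*P\|_2\big).
\end{equation}

We have $F=F_0+\sum_{j=1}^3F_j\Pi_j$, where $F_0$ is a bounded function and $F_j=-2\sum_lb_{jl}e_l$. By the choice of $e$, the functions $F_1,F_2,F_3$ have mean zero. First,
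$$\|FP\|_2/D'\le CR(RD)^{1/2}/D'=CD^{1/2}R^{17/12},\qquad\|F_0P\|_2\le C(RD)^{1/2}.$$
Next, $[H,\Pi_j]$ has degree one, so $\|(H-R^2)\Pi_jP\|\le CRD$ and $\|(1-P')\Pi_jP\|\le CRD/D'$. With Lemma \ref{L:QE} this gives
\begin{align*}
\|P'F_j\Pi_jP\|_2&\le\|P'F_jP'\|_2\,\|\Pi_jP\|+C\|(1-P')\Pi_jP\|\,\|P\|_2\\
&\le CR(R^{3/4}D')^{1/2}+C\frac{RD}{D'}(RD)^{1/2}\le CD^{3/2}R^{17/12}.
\end{align*}
By Lemma \ref{L:plane}, the last factor of \eqref{ZY} is $O(D^{1/2}R^{-11/24})$. Hence $|\cT_\gamma(ZY)|\le CMD^2R^{23/24}$. Inserting the three bounds in \eqref{three} proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{T:fourier}}

For every $\delta>0$ we have $|\mathbf 1_{(-\infty,R^2)}-\vartheta_\delta|\le w_\delta$, and therefore
\begin{equation}\label{tauber}
\Big|\int_{\T^*}e^{-ik\cdot\gamma}N(R^2,k)\,\rd k-\cT_\gamma(\vartheta_\delta(H))\Big|\le\cT_0(w_\delta(H)).
\end{equation}
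For $d=2$, take $\delta=R^\epsilon$ with $\epsilon<1$ and use Lemma \ref{L:smooth}.

For $d=3$, take $D=R^{1/96}$ and $\delta=1/D$. The functions $\vartheta_\delta-\vartheta_D$ and $w_\delta-D^{-2}w_D$ are supported in $[R^2-2D,R^2+2D]$ and have integral zero. Each is thus the derivative of a function $f$ supported in this interval, with $|f|,|f'|,|f''|\le CD$. Proposition \ref{P:fine} and Lemma \ref{L:smooth} give
\begin{align*}
\cT_\gamma(\vartheta_\delta(H))&=c_\gamma e_R(\gamma)+O(D)+O(D^3R^{23/24}),\\
\cT_0(w_\delta(H))&=O(R/D)+O(D^3R^{23/24}).
\end{align*}
All these errors are $O(R^{95/96})$, and \eqref{tauber} concludes the proof. \qed

\subsection{Distribution of the holonomy}

Let $\nu_\gamma$ be the image under $g_\gamma$ of the normalized Lebesgue measure on $\R^d/\Gamma$. It is a probability measure on $\R/2\pi\Z$, and $\int e^{in\theta}\rd\nu_\gamma(\theta)=c_{n\gamma}/|\cC|$. We call a probability measure on the circle \emph{balanced} if its sum with one of its rotations is $\rd\theta/\pi$. A balanced measure has a density bounded by $1/\pi$.

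\begin{lemma}\label{L:crit}
If $\nu_\gamma$ is not balanced for some $\gamma\in\Gamma\setminus\{0\}$, then there is $c>0$ such that $\fm(E)\ge cE^{(d-1)/4}$ for all large $E$. In particular, $\sigma(H)$ has finitely many gaps.
\end{lemma}

\begin{proof}
Suppose that $\fm(R_j^2)=o(R_j^{(d-1)/2})$ for some $R_j\to\infty$. The integral in Theorem \ref{T:fourier} has modulus at most $\fm(R^2)$. For $z\neq0$,
$$e_R(z)=\frac{RJ_1(R|z|)}{2\pi|z|}\quad(d=2),\qquad e_R(z)=\frac{\sin R|z|-R|z|\cos R|z|}{2\pi^2|z|^3}\quad(d=3).$$
Applying the theorem to $n\gamma$, we get
$$c_{n\gamma}\cos\big(nR_j|\gamma|-\tfrac{(d+1)\pi}4\big)\to0\qquad\text{for every }n\ge1 .$$
Let $\tau$ be a limit point modulo $2\pi$ of $4R_j|\gamma|$ if $d=2$, and of $2R_j|\gamma|$ if $d=3$. Then $c_{n\gamma}(1+e^{in\tau})=0$ for $n\ge1$, and by conjugation for all $n\ne0$. So $\nu_\gamma$ is balanced, a contradiction. The last assertion follows because only finitely many bands meet a bounded interval.
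\end{proof}

\subsubsection{Proof of Theorem \ref{T:3d}}

In a basis of $\Gamma$, the form $\bar b/2\pi$ is a singular integer matrix. So there is $\gamma\in\Gamma\setminus\{0\}$ with $\bar b(\cdot,\gamma)=0$. By \eqref{gradg}, $\nabla g_\gamma$ is periodic with mean zero, and $\gamma\cdot\nabla g_\gamma=0$. Hence $g_\gamma$ is a smooth real function on the two-dimensional torus $\R^3/(\Gamma+\R\gamma)$, and $\nu_\gamma$ is its distribution modulo $2\pi$.

This function has critical points. If all of them were non-degenerate extrema, the Poincar\'e--Hopf theorem would give the torus a positive Euler characteristic. So there is a critical point $x_0$ that is degenerate or is a saddle. Consider the area of the set $\{|g_\gamma-g_\gamma(x_0)|\le\varepsilon\}$ as $\varepsilon\to0$. At a non-degenerate saddle it is at least $c\,\varepsilon\log(1/\varepsilon)$, by the Morse lemma. At a degenerate point there are local coordinates in which $|g_\gamma-g_\gamma(x_0)|\le C(t_1^2+|t_2|^3)$, and the area is at least $c\,\varepsilon^{5/6}$. In both cases $\nu_\gamma$ has no bounded density. It is not balanced, and Lemma \ref{L:crit} applies. \qed

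\subsubsection{Proof of Theorem \ref{T:2d}}

Let $\mathcal G$ be the set of $b\in\mathcal B$ such that $\nu_\gamma$ is not balanced for some $\gamma\ne0$. This condition is not affected by adding a constant to $g_\gamma$, so by \eqref{gradg} it depends only on $b$. Assertion (1) is Lemma \ref{L:crit}. Up to a rotation, $\nu_\gamma$ depends weakly continuously on $b$ for the uniform norm. The balanced measures form a weakly closed set, because the group of rotations is compact. Hence $\mathcal G$ is open.

Given $\gamma\ne0$, rotate the coordinates so that $\gamma=(0,|\gamma|)$. By \eqref{gradg}, $g_\gamma(x)=g(x_1)$, with
$$g'(x_1)=-|\gamma|\int_0^1b(x_1,s|\gamma|)\,\rd s .$$
If $b$ has mean zero along a closed geodesic of direction $\gamma$, then $g$ has a critical point. The arc of radius $\varepsilon$ around the critical value has $\nu_\gamma$-measure at least $c\sqrt\varepsilon$. So $\nu_\gamma$ is not balanced, and $b\in\mathcal G$.

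Let $b$ be a non-constant trigonometric polynomial, and choose $\gamma\in\Gamma\setminus\{0\}$ orthogonal to one of its non-zero frequencies. Then $g'$ is a non-constant trigonometric polynomial. By the previous case we may assume that it has no zero, and after changing the sign of $g$, that it is positive. Let $T\Z$, $T>0$, be the projection of $\Gamma$ on the first axis. Then $g(x_1+T)=g(x_1)+2\pi p$ for an integer $p\ge1$, and the distribution of $g$ has the density
$$\frac1T\sum_{l=1}^p(g^{-1})'(\theta+2\pi l).$$
By Lemma \ref{L:trig}, the sum of this function and one of its translates is never constant. So $b\in\mathcal G$. This proves (2), and with it the density of $\mathcal G$.

Finally, suppose that the mean field $B$ is not zero. Take a non-zero vector $q$ in the dual of the original lattice, and choose the first axis along $q$. The field of Remark \ref{R:kepler} with $t=|q|/|B|$ belongs to $\mathcal B$. By Theorem \ref{T:per}, the corresponding operator has infinitely many gaps. \qed

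\end{document}
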